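# Markov uniqueness on Riemannian path spaces, and the Landau–Lifshitz–Gilbert equation with space-time white noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that bounded weakly differentiable functions on path and loop spaces of a compact Riemannian manifold are Sobolev limits of cylinder functions, both for the Cameron–Martin gradient and for the $L^2$ gradient. The first case gives Markov uniqueness for the Ornstein–Uhlenbeck operator. The second gives global existence and uniqueness in law of energy solutions to the one-dimensional Landau–Lifshitz–Gilbert equation with space-time white noise, for initial laws with bounded Gibbs density. This solution is the continuum limit of the thermal Heisenberg chain.

## 1. Known results and what is new

Brzeźniak, Gokhale and Manna [BGM] solve a controlled stochastic Landau–Lifshitz–Gilbert (LLG) equation. Their key point is that controls need only be *bounded* in $L^2$ along an approximation: one takes weak limits and pairs them with strongly convergent quantities. We use a similar weak compactness step for gradients of lattice approximations on path space. We settle three problems.

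**Markov uniqueness.** Driver and Röckner [DR] constructed the Ornstein–Uhlenbeck process on path and loop spaces. Whether its generator on cylinder functions determines it has remained open. Eberle [Eb] reduced this to the equality of a weak and a strong Sobolev space. For general compact manifolds, the best results I know are those of Elworthy and Li [EL1, EL2]. They characterize the weak space and show that $BC^2$ functions lie in the strong one, but leave equality open. Theorem A proves it.

**The $L^2$ Dirichlet form.** Röckner, Wu, Zhu and Zhu [RWZZ] constructed the Dirichlet form of the manifold-valued stochastic heat equation. They identify its uniqueness as the obstacle to convergence of discretizations. Bruned, Gabriel, Hairer and Zambotti [BGHZ], who construct local solutions by regularity structures, call this uniqueness "a hard open problem". Theorem B proves it on free path and loop spaces, in the sense that weak and strong domains agree.

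**LLG with white noise.** One-dimensional LLG is well posed for spatially regular noise [BGJ, GH, BGM]; see also [BGL]. For space-time white noise, [BGM] express the hope that a solution exists, and [Ne] gives a formal computation. The fixed-temperature spin-chain limit in [GMMN] uses coloured noise. The equations in [BGHZ, RWZZ] lack the precession term, which makes LLG a quasilinear system. Theorem C treats white noise with precession.

I do not claim essential self-adjointness, pathwise uniqueness, solvability from every initial path, or agreement with the solution of [BGHZ].

## 2. Statements

Let $M\subset\mathbb R^n$ be a compact connected Riemannian manifold without boundary, isometrically embedded. Let $P_y$ be the projection onto $T_yM$ and $p_t$ the heat kernel of $\frac12\Delta$. We consider four probability measures $\mu$ on continuous paths $\gamma$:

- **based paths:** Brownian motion from $o$ on $[0,1]$;
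- **based loops:** the Brownian bridge from $o$ to $o$ on $[0,1]$;
- **free paths:** Brownian motion on $[0,L]$ with uniform initial law;
- **free loops:** bridges on $\mathbb R/L\mathbb Z$, with base point distributed proportionally to $p_L(y,y)\,dy$.

An end of the parameter interval is *pinned* if the path is fixed there, and *free* otherwise. Write $/\!/_{c\to x}$ for stochastic parallel transport.

Let $\mathrm{Cyl}$ be the smooth functions of finitely many values $\gamma(x_j)$. For a random vector field $Y$ along $\gamma$, its divergence $\delta Y$ is defined by $E[Yg]=E[g\,\delta Y]$ for all $g\in\mathrm{Cyl}$. Thus $\delta(gY)=g\,\delta Y-Yg$. Section 3 shows that the divergences used below exist in every $L^p$, $p<\infty$.

### The Cameron–Martin gradient

In the based cases, let $\mathbb H$ consist of the fields $/\!/_{0\to x}h(x)$ with $h\in H^1$ vanishing at pinned ends. Its norm is $\|h'\|_{L^2}$. For $k\in\mathrm{Cyl}$,
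$$\nabla k=\sum_jK(\cdot,x_j)\,/\!/_{x_j\to\cdot}\nabla_jk,$$
where $K(x,c)=x\wedge c$ for paths and $K(x,c)=x\wedge c-xc$ for loops. Let $\mathbb D$ be the domain of the $L^2$ closure of $\nabla$, and put $\mathcal L=-\delta\nabla$.

**Theorem A.** *Let $\mu$ be the based path or based loop measure.*

1. *If $F$ is bounded, $\xi\in L^2(\mu;\mathbb H)$, and $E[F\,\delta(g\nabla k)]=E\langle\xi,g\nabla k\rangle_{\mathbb H}$ for all $g,k\in\mathrm{Cyl}$, then $F\in\mathbb D$.*
2. *Exactly one self-adjoint extension of $(\mathcal L,\mathrm{Cyl})$ generates a sub-Markovian semigroup.*
3. *On based paths, the weak Sobolev space $W^{2,1}$ of Elworthy and Li equals $\mathbb D$.*

### The $L^2$ gradient

In the free cases, let $\mathbf L$ be the Hilbert space of random tangent fields with $\|Y\|^2=E\int|Y(x)|^2dx<\infty$. Let $\mathcal C$ consist of the functions $G=g(\langle\gamma,\psi_1\rangle,\dots,\langle\gamma,\psi_k\rangle)$, with $g$ and $\psi_j$ smooth and $\langle\cdot,\cdot\rangle$ the $L^2$ product. Put $DG=\sum_j\partial_jg\,P_\gamma\psi_j$, and let $\mathsf H$ be the domain of the closure of $D$.

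A *hat at $c$* is a function $\varphi$ with $\varphi(c)=1$ which, on each side of $c$, either decreases linearly to zero and stays zero, or equals $1$ up to a free end. On the circle its support must be a proper arc. For a smooth vector field $V$ on $M$, define the *elementary field*
$$X(x)=\varphi(x)\,/\!/_{c\to x}V(\gamma(c)).\tag{1}$$
Let $\mathcal Y$ be the span of the fields $gX$, $g\in\mathrm{Cyl}$.

For free paths in $S^2$, let $\mathcal Y_{\rm rot}$ be the span of the fields $gX_h$. Here $g\in\mathrm{Cyl}$, $X_h=h\times\gamma$, and $h:[0,L]\to\mathbb R^3$ is continuous and piecewise linear. Girsanov's theorem, applied to the rotated path $e^{\theta h(x)\times}\gamma(x)$, gives
$$\delta X_h=\int_0^Lh'\cdot(\gamma\times d\gamma).\tag{2}$$

Both $\mathcal Y$ and $\mathcal Y_{\rm rot}$ are dense in $\mathbf L$, since $\mathrm{Cyl}$ is dense in $L^2(\mu)$ and hats span a dense subspace of $L^2(dx)$. Riemann sums give, for $G\in\mathcal C$ and $Y$ in either class,
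$$E[G\,\delta Y]=E\langle DG,Y\rangle.\tag{3}$$
Hence $D$ is closable and (3) holds on $\mathsf H$.

**Theorem B.** *Let $\mu$ be the free path or free loop measure. Suppose that $F$ is bounded, $\xi\in\mathbf L$, and $E[F\,\delta Y]=E\langle\xi,Y\rangle$ for all $Y\in\mathcal Y$. Then $F\in\mathsf H$ and $DF=\xi$. For free paths in $S^2$, one may replace $\mathcal Y$ by $\mathcal Y_{\rm rot}$.*

Bounded functions are dense in every Dirichlet space. So $(\|DF\|^2,\mathsf H)$ has no proper Dirichlet extension whose elements are weakly differentiable in this sense.

### The LLG equation

Let $\mu$ be the free path measure on $S^2$ and let $\alpha>0$. With Neumann conditions on $[0,L]$, consider
$$\partial_tm=B(m)(\partial_x^2m+\sigma\dot W),\qquad B(m)v=m\times v-\alpha\,m\times(m\times v).\tag{4}$$
Here $\dot W$ is $\mathbb R^3$-valued space-time white noise and $\sigma^2=2\alpha/(1+\alpha^2)$. Other temperatures reduce to this one by scaling.

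The thermal Heisenberg chain has sites $x_i=(i-\frac12)\varepsilon$, $1\le i\le N$, with $\varepsilon=L/N$, and solves
$$dm_i=B(m_i)\Big(\frac{m_{i+1}-2m_i+m_{i-1}}{\varepsilon^2}\,dt+\frac{\sigma}{\sqrt\varepsilon}\circ dW_i\Big),\tag{5}$$
with $m_0=m_1$ and $m_{N+1}=m_N$. Let $\bar m^N$ be its linear interpolation, constant near the ends. Write $J$ for the map $v\mapsto\gamma\times v$.

The next definition adapts the energy solutions of [GJ, GP].

**Definition.** An *energy solution* of (4) is a continuous $C([0,L];S^2)$-valued process $(m_t)_{t\ge0}$ with these properties.

- **(a)** $\mathrm{Law}(m_t)\le C\mu$ for all $t$.
- **(b)** For $Y\in\mathcal Y_{\rm rot}$, the variable $I_t(Y)=\int_0^t\delta Y(m_s)\,ds$ satisfies $\|I_t(Y)\|_2\le C_t\|Y\|$. Thus $I_t$ extends continuously to $\mathbf L$.
- **(c)** For $G\in\mathcal C$, the process $\mathsf M^G_t=G(m_t)-G(m_0)+I_t((\alpha-J)DG)$ is a martingale in the filtration of $m$.

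Functions on $(S^2)^N$ are regarded as functions of $\gamma$ by evaluation at the sites.

**Theorem C.** *Let $F_0$ be a bounded probability density with respect to $\mu$.*

1. *There is an energy solution with initial law $F_0\mu$, and it is unique in law. It is Markov, $\mu$ is invariant, and it is locally Hölder of every order below $\frac14$ in $t$ and $\frac12$ in $x$.*
2. *Start (5) from $f_N\nu_N$, where $\nu_N\propto\exp(-\sum_i|m_{i+1}-m_i|^2/2\varepsilon)\prod_i dm_i$. Assume the densities $f_N$ are continuous, uniformly bounded, and converge to $F_0$ in $\mu$-probability. Then $\bar m^N$ converges in law, locally uniformly, to this solution.*
3. *Put $\mathcal J_s(h)=-\int h'\cdot(m_s\times d_xm_s)$. Let $h_{s,\varepsilon}$ be the linear interpolation of $m_s(x_i)\times\psi(x_i)$. On an extended probability space there is a cylindrical Wiener process $W$ such that, for smooth $\psi$,*
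$$\begin{aligned}\langle m_t-m_0,\psi\rangle={}&\int_0^t\mathcal J_s(\psi)\,ds+\sigma\int_0^t\langle\psi,B(m_s)\,dW_s\rangle\\&+\alpha\lim_{\varepsilon\to0}\int_0^t\Big[\mathcal J_s(h_{s,\varepsilon})-2\sum_i\psi(x_i)\cdot m_s(x_i)\Big]ds,\end{aligned}\tag{6}$$
*where the limit is in $L^2$.*

Here $\mathcal J_s(h)$ is the weak form of $\langle m_s\times\partial_x^2m_s,h\rangle$. So (6) is the usual weak formulation of LLG, with the damping term and the divergent Stratonovich correction taken together.

## 3. Conditioning on a lattice

Constants never depend on the lattice. We write $O_*(a)$ for a variable whose $L^p$ norm is at most $C_pa$ for every $p<\infty$, and $O(\varepsilon^\infty)$ for decay faster than every power of $\varepsilon$.

We repeatedly use the following domination property.

**(D)** On each half of the parameter set, $\mu$ has bounded density with respect to a Brownian motion with some initial law. On the second half of a based loop, this motion runs backwards. For free loops, any half-circle may be used.

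For a hat at $c$, put $\varphi_\pm(s)=\varphi(c\pm s)$. Let $b^\pm$ be the antidevelopment of $s\mapsto\gamma(c\pm s)$ in $T_{\gamma(c)}M$, and set
$$Z^\pm=\int\big(\varphi_\pm'+\tfrac12\varphi_\pm\,\mathrm{Ric}\big)\,db^\pm,$$
with $\mathrm{Ric}$ read in the parallel frame. This is a Stratonovich integral plus an ordinary integral with bounded integrand. Stratonovich integrals can be computed in either direction. By (D), $Z^\pm$ is therefore defined up to pinned ends, lies in every $L^p$, and depends $L^p$-continuously on the endpoints of the hat.

**Lemma 1.** *The field (1) has divergence*
$$\delta X=\langle V(\gamma(c)),Z^++Z^-\rangle-\operatorname{div}V(\gamma(c)).\tag{7}$$

*Proof.* We use the Bismut–Driver formula ([Dr], [Hs, Ch. 8]). For Brownian motion from $y$, deterministic $h\in H^1$ and $g\in\mathrm{Cyl}$, it reads
$$E_y[(/\!/h)g]=\langle\nabla_yE_yg,h(0)\rangle+E_y\Big[g\int\langle h'+\tfrac12\mathrm{Ric}\,h,db\rangle\Big].$$
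For stationary Brownian motion, the two sides of $c$ are independent Brownian motions given $\gamma(c)=y$. Apply the formula to each factor of a product $g^-g^+$ of functions of the two sides, and integrate by parts in $y$. Such products span a $C^1$-dense set, so (7) holds for free paths.

Now take another $\mu$, and suppose the support of $\varphi$ avoids pinned ends. On that support, $\mu$ has a smooth density with respect to stationary Brownian motion. It depends only on the path at endpoints where $\varphi=0$, so $X$ annihilates it. By the Markov property, the rest of the path can be integrated out, and (7) follows. Finally, let the support expand to the pinned ends. ∎

The function $K(\cdot,c)$ is a multiple of a hat. Hence Lemma 1 also provides $\delta(g\nabla k)$.

On $S^2$ we may replace (1) by its *rotational version*
$$X(x)=\varphi(x)\big(\gamma(c)\times V(\gamma(c))\big)\times\gamma(x),$$
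which belongs to $\mathcal Y_{\rm rot}$. Rotations of $S^2$ are divergence free. So (2) gives (7), with $Z^\pm=\big(\int\varphi'\,\gamma\times d\gamma\big)\times\gamma(c)$, integrated over the corresponding side of $c$. In both versions $X(c)=V(\gamma(c))$ and $|X|\le\varphi\,|V(\gamma(c))|$.

**Lattices.** In the based cases, take $\varepsilon=2^{-k}$ and use the multiples of $\varepsilon$ in $[0,1]$ other than pinned ends. In the free cases, take $\varepsilon=2^{-k}L$ and use $\Lambda(s,\varepsilon)=(s+\varepsilon\mathbb Z)\cap[0,L)$.

Call the points $x_1,\dots,x_N$. Put $\gamma_i=\gamma(x_i)$ and $\mathcal G=\sigma(\gamma_1,\dots,\gamma_N)$. The points cut the parameter set into *cells*. Given $\mathcal G$, the paths on different cells are independent.

Let $\varphi_i$ be the hat at $x_i$ that reaches zero at the neighbouring lattice points or pinned ends. On a side with no such neighbour it is constant. Let $X_{i,V}$ and $Z_i^\pm$ be the associated objects.

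Choose a smooth cutoff $0\le\vartheta\le1$ of the distance $d(y,z)$, equal to $1$ near zero and supported below the injectivity radius. Put $\ell(y,z)=\vartheta\exp_y^{-1}z$. Let $\tau(y,z)$ be $\vartheta$ times parallel transport along the minimizing geodesic from $y$ to $z$.

**Lemma 2.** *For Brownian motion from $y$ with antidevelopment $b$, uniformly in $y$,*
$$/\!/_{0\to\varepsilon}-\tau(y,\gamma(\varepsilon))=O_*(\varepsilon),\qquad b_\varepsilon-\ell(y,\gamma(\varepsilon))=O_*(\varepsilon^{3/2}).\tag{8}$$
*In either version, $Z_i^\pm$ is the sum of a $\mathcal G$-measurable vector and a remainder $R_i^\pm=O_*(\varepsilon^{1/2})$. The remainder depends only on the path in the adjacent closed cell on that side.*

*Proof.* The covariant $z$-derivatives of $\tau(y,z)$ and $d_z\ell(y,z)$ vanish at $z=y$. By Itô's formula, each of
$$/\!/_{0\to s}^{-1}\tau(y,\gamma(s))-I,\qquad d_z\ell(y,\gamma(s))\,/\!/_{0\to s}-I$$
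is a stochastic integral with integrand $O(d(y,\gamma))$ plus a term with bounded drift. Both are therefore $O_*(s)$. Also $\Delta_z\ell=O(d(y,z))$, so Itô's formula for $\ell$ gives the second estimate in (8).

The backward antidevelopment over the cell is $-/\!/_{0\to\varepsilon}b_\varepsilon$, and $\ell(z,y)=-\tau(y,z)\ell(y,z)$ near the diagonal. Hence the second estimate also holds backwards.

The Ricci part of $Z_i^\pm$ is $O_*(\varepsilon^{1/2})$. The other part is zero or $-b^\pm_\varepsilon/\varepsilon$. This proves the last claim for (1).

For the rotational version, put $u=\gamma-y$. Then
$$\int_0^\varepsilon\gamma\times d\gamma=y\times\gamma(\varepsilon)+\int_0^\varepsilon u\times du.$$
Only the component tangent at $y$ enters $Z^+$. Each term in that component of $u\times du$ contains $u\cdot y=-|u|^2/2$ or its differential. That differential has diffusion coefficient $O(|u|)$ and bounded drift. The tangential part of the last integral is thus $O_*(\varepsilon^{3/2})$. Reversibility handles $Z^-$. ∎

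The next lemma is a covariance formula of the kind used in two-scale analysis [GOVW]. For finite-dimensional approximation of path space, compare [AD].

**Lemma 3.** *Let $F$ be bounded. Suppose square-integrable vectors $\xi_i\in T_{\gamma_i}M$ satisfy*
$$E[F\,\delta(gX_{i,V})]=E[g\langle\xi_i,V(\gamma_i)\rangle]\tag{9}$$
*for all $i$, $V$ and $g\in C^\infty(M^N)$. Then $f=E[F|\mathcal G]$ lies in $H^1(M^N)$, and $\nabla_if=E[\xi_i|\mathcal G]-c_i$. With $\kappa_i^\pm=E[|R_i^\pm|^2\,|\,\mathcal G]$, the errors satisfy*
$$\Big(\sum_i|c_i|\Big)^2\le2\operatorname{Var}(F|\mathcal G)\sum_{i,\pm}\kappa_i^\pm,\qquad\sum_i|c_i|^2\le4\operatorname{Var}(F|\mathcal G)\max_{i,\pm}\kappa_i^\pm.\tag{10}$$

*Proof.* Put $c_i=\operatorname{Cov}(F,R_i^++R_i^-\,|\,\mathcal G)$. All terms of $\delta(gX_{i,V})$ other than the remainders are $\mathcal G$-measurable. Therefore
$$E[f\,\delta(gX_{i,V})]=E\big[g\langle E[\xi_i|\mathcal G]-c_i,V(\gamma_i)\rangle\big].$$
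On lattice functions, $X_{i,V}$ acts as $V$ in the $i$th variable. Hence $E[\delta(gX_{i,V})|\mathcal G]=-q^{-1}\operatorname{div}_i(qgV)$, where $q$ is the smooth positive density of $(\gamma_i)$. This identifies the weak derivative of $f$, which lies in $L^2$.

For a cell $I$, put $F_I=E[F\,|\,\mathcal G,\gamma|_I]-f$ and $a_I=E[F_I^2|\mathcal G]$. The $F_I$ are conditionally orthogonal, so Bessel's inequality gives $\sum_Ia_I\le\operatorname{Var}(F|\mathcal G)$. If $R_i^\pm$ belongs to the cell $I$, then
$$|\operatorname{Cov}(F,R_i^\pm|\mathcal G)|^2\le a_I\kappa_i^\pm.$$
Each cell occurs at most twice, and (10) follows. ∎

## 4. Proof of Theorem A

Regard maps between tangent spaces as $n\times n$ matrices, with the Hilbert–Schmidt norm.

**Lemma 4.** *Parallel transport $T$ across a cell has entries in $\mathbb D$, and $|\nabla T|=O_*(1)$.*

*Proof.* Traverse the cell in the direction given by (D), so that we may estimate under Brownian motion. Subdivide it at $t_0,\dots,t_k$ with step $\eta$. Put $y_j=\gamma(t_j)$ and $S_j=\tau(y_{j-1},y_j)\cdots\tau(y_0,y_1)$.

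The covariant Laplacian $\Delta_z\tau$ vanishes at $z=y$, by antisymmetry of curvature. The first Itô expansion in Lemma 2, over one step, is thus a centred $O_*(\eta)$ term plus $O_*(\eta^{3/2})$. Telescoping $/\!/^{-1}_{t_0\to t_j}S_j$ gives $S_k\to T$ in $L^2$.

Always $|\nabla S_k|\le Ck$. Outside an event of probability $O(k^{-\infty})$, all factors of $S_k$ are isometries. There the covariant derivative of $S_k$ along $/\!/_{t_0\to\cdot}h$ is
$$S_k\sum_j\big(A_jh(t_j)+A_j'h(t_{j+1})\big),\qquad A_jv=S_{j+1}^*\,(\nabla^{(1)}_{/\!/v}\tau)(y_j,y_{j+1})\,S_j.$$
Here $A_j'$ is defined likewise, by differentiating the second argument of $\tau$.

Both derivatives of $\tau$ vanish on the diagonal. By Taylor's formula and (8), each of $A_j,A_j'$ is a bounded predictable linear function of $b_{t_{j+1}}-b_{t_j}$, plus $O_*(\eta)$. Burkholder's inequality bounds the maximum of their partial sums by $O_*(1)$. Summation by parts then bounds the derivative by $O_*(1)(\|h\|_\infty+\|h'\|_{L^1})$.

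The ordinary matrix derivative differs from the covariant one by bounded endpoint terms. So $|\nabla S_k|=O_*(1)$, and weak compactness completes the proof. ∎

### Part 1

*Step 1: admissible test fields.* By closure, the hypothesis holds for all $g\in\mathbb D$, with $\delta(g\nabla k)=g\,\delta\nabla k-\langle\nabla g,\nabla k\rangle_{\mathbb H}$.

The hat $\varphi_i$ is a linear combination of the $K(\cdot,x_j)$ with $|j-i|\le1$. Moreover,
$$K(\cdot,x_j)\,/\!/_{x_i\to\cdot}V(\gamma_i)=\sum_{a=1}^n\big(/\!/_{x_i\to x_j}V(\gamma_i)\big)^a\,\nabla\gamma_j^a.$$
By Lemma 4, the coefficients are bounded elements of $\mathbb D$. Hence, for $X=X_{i,V}$ and bounded $g\in\mathbb D$,
$$E[F(g\,\delta X-Xg)]=E[g\langle\xi,X\rangle_{\mathbb H}].\tag{11}$$
The divergence here is that of Lemma 1, by uniqueness of divergences.

*Step 2: a cutoff.* For a cell $I$, let $T_I$ be the transport across it and $\tau_I$ the value of $\tau$ at its endpoints. Put
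$$Q^2=\varepsilon^{-1}\sum_I|T_I-\tau_I|^2.$$
Under Brownian motion, (8) shows that each term $\varepsilon^{-1}|T_I-\tau_I|^2$ is $O_*(\varepsilon)$, with conditional mean at most $C\varepsilon$ given the past. Burkholder's inequality and (D), applied on each half, give $Q^2\le C_0+O_*(\varepsilon^{1/2})$. Thus $\mu(Q^2>C_0+1)=O(\varepsilon^\infty)$.

Let $\chi\in[0,1]$ be a fixed smooth function of $Q^2$, equal to $1$ below $C_0+1$ and $0$ above $C_0+2$. Lemma 4 gives $|\nabla Q^2|=O_*(\varepsilon^{-2})$. Hence $\chi\to1$ in $\mathbb D$.

Replace $g$ by $g\chi$ in (11). This shows that $\chi F$ satisfies (11) with $\zeta=\chi\xi+F\nabla\chi$ in place of $\xi$. The field $\zeta$ is bounded in $L^2$ and vanishes where $Q^2>C_0+2$.

*Step 3: a uniform gradient bound.* Apply Lemma 3 to $f=E[\chi F|\mathcal G]$. Then $f\in\mathbb D$, since smooth functions are dense in $H^1(M^N)$.

Let $\gamma'$ be a conditionally independent copy of $\gamma$ given $\mathcal G$. Primes on random quantities refer to this copy, and $E'$ integrates it out. Put $U_i=/\!/_{0\to x_i}$, $O_i=(U_i')^{-1}U_i$ and $h_i=h(x_i)$. Lemma 3 gives
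$$\langle\nabla f,/\!/h\rangle_{\mathbb H}=E'\Big\langle\zeta',\,/\!/'\sum_i\varphi_iO_ih_i\Big\rangle_{\mathbb H}-\sum_i\langle c_i,U_ih_i\rangle.$$

Across a cell $I$, the increment of $O$ has norm $|T_I-T_I'|$. Also $\tau_I=\tau_I'$ and $\|h\|_\infty\le|/\!/h|_{\mathbb H}$. The field paired with $\zeta'$ therefore has norm at most $(1+Q+Q')\,|/\!/h|_{\mathbb H}$. The cutoffs bound both $Q$ and $Q'$, so
$$\chi|\nabla f|_{\mathbb H}\le C\,E\big[|\zeta|_{\mathbb H}\,\big|\,\mathcal G\big]+\sum_i|c_i|.$$
By (10) and Lemma 2, $E(\sum_i|c_i|)^2\le CN\varepsilon\|F\|_\infty^2\le C$.

Thus $\chi f$ is bounded in $\mathbb D$. It converges to $F$ in $L^2$, by martingale convergence and $\chi\to1$. Weak compactness gives $F\in\mathbb D$. ∎

### Part 2

This deduction is due to Eberle [Eb]; here is a short version. The Friedrichs extension is Markovian. Let $P_t$ be the semigroup of any extension as in the statement, and let $\mathcal E$ be its Dirichlet form.

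Since $\mathcal L1=0$, we have $P_t1=1$. Let $\pi_t(d\gamma,d\gamma')=\mu(d\gamma)P_t(\gamma,d\gamma')$, and write $[k]=k(\gamma')-k(\gamma)$. Take a bounded $F\in\operatorname{Dom}\mathcal E$ and $Y=\sum_jg_j\nabla k_j$. Expand the products, using symmetry and $\mathcal L(gk)=g\mathcal Lk+k\mathcal Lg+2\langle\nabla g,\nabla k\rangle_{\mathbb H}$. As $t\to0$, this gives
$$\frac1{2t}\int[F]\sum_jg_j(\gamma)[k_j]\,d\pi_t\to E[F\,\delta Y],\qquad\frac1{2t}\int\Big|\sum_jg_j(\gamma)[k_j]\Big|^2d\pi_t\to E|Y|_{\mathbb H}^2.$$
Also $\int[F]^2d\pi_t\le2t\,\mathcal E(F,F)$. Hence $|E[F\,\delta Y]|^2\le\mathcal E(F,F)\,E|Y|^2_{\mathbb H}$.

The Riesz theorem and Part 1 give $F\in\mathbb D$. Bounded functions are dense in $\operatorname{Dom}\mathcal E$, and $\mathbb D$ is a closed subspace on which the two forms agree. So the forms coincide. ∎

### Part 3

Let $\mathcal I$ be the Itô map of $d\gamma=P_\gamma\circ dw$. We use two results of [EL1, Theorem 4, §3.2 and Proposition 7], proved in [EL2].

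- $F\in W^{2,1}$ if and only if $F\circ\mathcal I$ lies in the first-order $L^2$ Sobolev space of flat Wiener space.
- If $\hat Y=\int_0^\cdot(\frac{D}{dx}+\frac12\mathrm{Ric})Y\,dx$, composed with $\mathcal I$, lies in the domain of the flat divergence, then $E[\delta\hat Y|\mathcal I]=(\delta Y)\circ\mathcal I$.

For $Y=\sum_jg_j\nabla k_j$, the lift $\hat Y$ is Malliavin differentiable in $L^2$, because $(\gamma,/\!/)$ solves a smooth SDE on a compact manifold. Thus, for $F\in W^{2,1}$,
$$|E[F\,\delta Y]|\le C\|\nabla(F\circ\mathcal I)\|_2\,\|Y\|_{L^2(\mu;\mathbb H)}.$$
The same bound holds for the truncations of $F$. By Part 1 they lie in $\mathbb D$. The bound controls their gradients, which lie in the closure of the test fields. Weak compactness gives $F\in\mathbb D$. The inclusion $\mathbb D\subset W^{2,1}$ holds by definition. ∎

## 5. Proof of Theorem B

Assume $|F|\le1$. For the lattice $\Lambda(s,\varepsilon)$, put $f=E[F|\mathcal G]$ and $v(\varepsilon)=E(F-f)^2$. All estimates are uniform in $s$.

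*Step 1: a preliminary bound.* In either version, (9) holds with $|\xi_i|\le\int\varphi_i|\xi|\,dx$. Since $\sum_i\varphi_i=1$ and $\int\varphi_i\le2\varepsilon$, we have $\sum_iE|\xi_i|^2\le2\varepsilon\|\xi\|^2$.

Lemma 2 gives $\|\max\kappa_i^\pm\|_4\le CN^{1/4}\varepsilon\le C\varepsilon^{3/4}$. Since $\operatorname{Var}(F|\mathcal G)\le1$, (10) and Cauchy–Schwarz yield
$$\sum_iE|\nabla_if|^2\le C\varepsilon+C\varepsilon^{3/4}v(\varepsilon)^{1/2}.\tag{12}$$

*Step 2: decay of $v$.* Condition on the coarser lattice $\Lambda(s,2\varepsilon)$. The values $w$ at the new points are independent. Each has density proportional to $p_\varepsilon(y,w)p_\varepsilon(w,z)$, where $y,z$ are the neighbouring values. Near a free end, the second factor may be absent.

Fix a small $r>0$. For $d(y,w)\le2r$, the heat kernel is comparable to $\varepsilon^{-\dim M/2}e^{-d(y,w)^2/2\varepsilon}$ [Hs, §5.1]. Suppose $d(y,z)\le r$. In normal coordinates on $B(y,r)$, the function $\frac12(d(y,w)^2+d(w,z)^2)$ has Hessian at least $I$, as does its first term alone.

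By the Brascamp–Lieb inequality and bounded perturbation, the law of $w$ conditioned on this ball has Poincaré constant at most $C\varepsilon$. So does the product of these laws.

The event that all these distance restrictions hold has probability $1-O(\varepsilon^\infty)$. Apply the product Poincaré inequality on this event, and use $|f|\le1$ off it. With (12), this gives
$$v(2\varepsilon)-v(\varepsilon)\le C\varepsilon\sum_iE|\nabla_if|^2+O(\varepsilon^\infty)\le C\varepsilon.$$
Martingale convergence gives $v(\varepsilon)\to0$. Summing over dyadic scales gives $v(\varepsilon)\le C\varepsilon$. Substituting in (12),
$$\sum_iE|\nabla_if|^2\le C\varepsilon.\tag{13}$$

*Step 3: averaging over shifts.* The gradient of a lattice function consists of point masses. Averaging over $s$ spreads them out.

For $0<s<\varepsilon$, write $f_s\in H^1(M^N)$ for the function above. The law of $\gamma|_{\Lambda(s,\varepsilon)}$ does not depend on $s$. The map $s\mapsto f_s$ is weakly continuous in $L^2$ and bounded in $H^1$, so it belongs to $L^2((0,\varepsilon);H^1(M^N))$. For $u$ in this space, define
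$$\mathcal Tu=\frac1\varepsilon\int_0^\varepsilon u_s(\gamma|_{\Lambda(s,\varepsilon)})\,ds.$$
We claim that $\mathcal Tu\in\mathsf H$ and
$$\|D\mathcal Tu\|^2=\varepsilon^{-2}\int_0^\varepsilon\sum_iE|\nabla_iu_s|^2\,ds.\tag{14}$$

By density, it suffices to treat smooth $u$ with compact support in $s$. Extend $u$ smoothly to $(\mathbb R^n)^N$. Then $\mathcal Tu$ is continuously differentiable on continuous $\mathbb R^n$-valued paths. Its derivative is represented by the continuous function $\Psi(\gamma)$ equal to $\varepsilon^{-1}\partial_iu_s$ at the $i$th point of $\Lambda(s,\varepsilon)$.

For a smooth partition of unity $(\theta_j)$ of small mesh, put $\mathcal K\gamma=\sum_j\theta_j\int\theta_j\gamma\big/\!\int\theta_j$. Then $\mathcal Tu\circ\mathcal K\in\mathcal C$, with gradient $P_\gamma\mathcal K\Psi(\mathcal K\gamma)$. As the mesh tends to zero, the function and its gradient converge boundedly to $\mathcal Tu$ and $P_\gamma\Psi(\gamma)$. This proves (14).

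By (13) and (14), $\mathcal Tf$ is bounded in $\mathsf H$. By Step 2, $\|\mathcal Tf-F\|_2\le C\varepsilon^{1/2}$. Weak compactness gives $F\in\mathsf H$. Finally, (3) and density of the test fields give $DF=\xi$. ∎

## 6. Proof of Theorem C

On $\mathsf H$, define
$$a(F,G)=E\langle(\alpha-J)DF,DG\rangle.$$
This form is closed and sectorial, because $a(F,F)=\alpha\|DF\|^2$ and $J$ is an isometry of $\mathbf L$. Its generator $\mathcal A$ generates a contraction semigroup on $L^2(\mu)$, and $\operatorname{Dom}\mathcal A$ is dense in $\mathsf H$. Put $\mathcal R_\lambda=(\lambda-\mathcal A)^{-1}$.

### 6.1. Uniqueness

Fix $u\in\operatorname{Dom}\mathcal A$. We claim that $(-\mathcal Au,(\alpha-J)Du)$ lies in the closure of $\{(\delta Y,Y):Y\in\mathcal Y_{\rm rot}\}$ in $L^1(\mu)\times\mathbf L$.

Let $(F,-\xi)\in L^\infty\times\mathbf L$ annihilate this set. Theorem B gives $F\in\mathsf H$ and $\xi=DF$. The functional therefore takes the value $-E[F\mathcal Au]-a(u,F)=0$ on our pair. Hahn–Banach proves the claim.

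For any energy solution, (a) and (b) now give
$$I_t((\alpha-J)Du)=-\int_0^t\mathcal Au(m_s)\,ds.\tag{15}$$
Property (c) extends by continuity to $G\in\mathsf H$. So $u(m_t)-\int_0^t\mathcal Au(m_s)\,ds$ is a martingale. Taking $u=\mathcal R_\lambda F$, with $F$ bounded and continuous, yields
$$E\Big[\int_0^\infty e^{-\lambda t}F(m_{s+t})\,dt\,\Big|\,\mathcal F_s\Big]=\mathcal R_\lambda F(m_s).$$
By uniqueness of Laplace transforms, $E[F(m_{s+t})|\mathcal F_s]=e^{t\mathcal A}F(m_s)$. This proves the Markov property and uniqueness in law.

### 6.2. The chain

Let $D_Nf$ equal $\varepsilon^{-1}\nabla_if$ on $((i-1)\varepsilon,i\varepsilon)$. With $H_N=\sum_i|m_{i+1}-m_i|^2/2\varepsilon$ and $J_i=m_i\times$, the generator of (5) is
$$\mathcal A_N=\varepsilon^{-1}\sum_i\big(\alpha\Delta_i-(\alpha+J_i)\nabla_iH_N\cdot\nabla_i\big).$$
Since $\operatorname{div}_i(J_i\nabla_if)=0$,
$$-\int g\,\mathcal A_Nf\,d\nu_N=\int\langle(\alpha-J)D_Nf,D_Ng\rangle\,d\nu_N.\tag{16}$$
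So $\nu_N$ is invariant, and time reversal changes the sign of $J$. The $\nu_N$-divergence of $(h_i\times m_i)_i$ is
$$\delta_N(h)=\varepsilon^{-1}\sum_i(h_{i+1}-h_i)\cdot(m_i\times m_{i+1}).$$

Under $\nu_N$, the spins form an isotropic random walk with steps $O_*(\varepsilon^{1/2})$ and conditional mean step $O(\varepsilon)$. The vectors $m_i\times m_{i+1}$ are martingale differences. Burkholder's inequality gives
$$\bar m^N(x)-\bar m^N(y)=O_*(|x-y|^{1/2}),\qquad\|\delta_N(h)\|_p^2\le\frac{C_p}\varepsilon\sum_i|h_{i+1}-h_i|^2.\tag{17}$$

Let $\rho_N$ be the density of $\nu_N$ with respect to the $\mu$-law of $(\gamma(x_i))_i$. We claim
$$\sqrt{\rho_N}\to1\quad\text{in }L^2(\mu).\tag{18}$$
At distance $d\le1$, the two step kernels are
$$k_\varepsilon=\frac{e^{-(1-\cos d)/\varepsilon}}{2\pi\varepsilon(1-e^{-2/\varepsilon})},\qquad p_\varepsilon=\frac{e^{-d^2/2\varepsilon}}{2\pi\varepsilon}\big(1+O(\varepsilon+d^2)\big).$$
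For $d\le\varepsilon^{0.45}$ their ratio is $1+O(\varepsilon^{0.8})$. Both give mass $O(\varepsilon^\infty)$ to the complement. Hence
$$E\sqrt{\rho_N}=\Big(1-\tfrac12\int(\sqrt{k_\varepsilon}-\sqrt{p_\varepsilon})^2\Big)^{N-1}=(1-O(\varepsilon^{1.6}))^{N-1}\to1,$$
which proves (18).

**Lemma 5.** *Let $f_N$ be continuous and uniformly bounded, with $f_N\to F$ in $\mu$-probability. Put $u_N=(\lambda-\mathcal A_N)^{-1}f_N$. Then $u_N$ is uniformly bounded and converges to $\mathcal R_\lambda F$ in $\mu$-probability. Moreover, $\sqrt{\rho_N}D_Nu_N\to D\mathcal R_\lambda F$ in $L^2(\mu\otimes dx)$.*

*Proof.* The maximum principle bounds $u_N$, and (16) bounds $\xi_N=\sqrt{\rho_N}D_Nu_N$ in $L^2$. Along a subsequence, $u_N\to u$ weak-$*$ in $L^\infty$ and $\xi_N\to\xi$ weakly in $L^2$. Continuity of $\gamma$ shows that $\xi$ is tangent.

Fix $gX_h\in\mathcal Y_{\rm rot}$. Obtain $g_N$ by moving the evaluation points of $g$ to nearest sites. Let $X_{h,N}$ be the step function with values $h(x_i)\times\gamma(x_i)$. Integration by parts under $\nu_N$ reads
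$$E\big[u_N\rho_N(g_N\delta_N(h)-X_hg_N)\big]=E\langle\xi_N,\sqrt{\rho_N}\,g_NX_{h,N}\rangle.$$

The Itô sums $\delta_N(h)$ converge to (2) in probability. By (17), $\sqrt{\rho_N}\delta_N(h)$ is bounded in $L^2(\mu)$. With (18), this gives $\rho_N\delta_N(h)\to\delta X_h$ in $L^1$. Each side therefore pairs a weakly convergent factor with a strongly convergent one. In the limit, $E[u\,\delta Y]=E\langle\xi,Y\rangle$ for $Y\in\mathcal Y_{\rm rot}$. Theorem B gives $u\in\mathsf H$ and $Du=\xi$.

For $G\in\mathcal C$, put $G_N=G(\bar m^N)$. Then $G_N\to G$ and $D_NG_N\to DG$ boundedly. Testing the resolvent equation with $G_N$ gives $\lambda E[uG]+a(u,G)=E[FG]$. So $u=\mathcal R_\lambda F$. Finally,
$$\lambda E[\rho_Nu_N^2]+\alpha\|\xi_N\|^2=E[\rho_Nf_Nu_N]\to E[Fu]=\lambda E[u^2]+\alpha\|Du\|^2,$$
which upgrades both weak convergences to strong ones. ∎

### 6.3. Convergence

First take the stationary chain and $G=\langle\cdot,\psi\rangle$. Then $G_N=\varepsilon\sum_i\psi_i\cdot m_i$, where $\psi_i=\varepsilon^{-1}\int\varphi_i\psi$ is a local average. The antisymmetric part of $\mathcal A_N$ sends $G_N$ to $-\delta_N((\psi_i)_i)$.

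Subtract the forward and backward martingale decompositions, as in [LZ]. The symmetric drift cancels. Both martingales have bracket rate at most $2\alpha\|\psi\|_{L^2}^2$, so (17) gives
$$\langle\bar m^N_t-\bar m^N_s,\psi\rangle=O_*\big(|t-s|^{1/2}\|\psi\|_{L^2}+|t-s|\,\|\psi'\|_{L^2}\big).$$
Take a bump of mass one and width $r=|t-s|^{1/2}$ near $x$. Using (17) again,
$$\bar m^N_t(x)-\bar m^N_s(x)=O_*\big(r^{1/2}+|t-s|^{1/2}r^{-1/2}+|t-s|r^{-3/2}\big)=O_*(|t-s|^{1/4}).$$
Kolmogorov's criterion gives tightness and the stated Hölder regularity. These bounds persist for uniformly bounded initial densities $f_N$.

Let $F_1,\dots,F_k$ be bounded and continuous on $C([0,L];\mathbb R^3)$. Take the Laplace transform of
$$E\big[F_1(\bar m^N_{t_1})F_2(\bar m^N_{t_1+t_2})\cdots F_k(\bar m^N_{t_1+\dots+t_k})\big]$$
in $(t_1,\dots,t_k)$. By repeated use of Lemma 5, it converges to
$$E\big[F_0\,\mathcal R_{\lambda_1}(F_1\mathcal R_{\lambda_2}(F_2\cdots\mathcal R_{\lambda_k}F_k))\big].$$
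Every limit point is therefore the Markov process with initial law $F_0\mu$ and semigroup $e^{t\mathcal A}$. It is sphere-valued. Taking $f_N=1$ shows that $\mu$ is invariant.

### 6.4. The limit is an energy solution

It suffices to treat the stationary process, since weighting by $F_0(m_0)$ preserves all the required properties. Property (a) is clear.

For $u\in\operatorname{Dom}\mathcal A$, the Dynkin martingale has stationary increments, so its variance is linear in $t$. Letting $t\to0$ identifies this variance as $2t\,a(u,u)=2\alpha t\|Du\|^2$.

We use the Kipnis–Varadhan argument [KV]. Suppose $w\in L^2(\mu)$ satisfies $|E[wG]|\le\beta\|DG\|$ on $\mathsf H$. Then $u=\mathcal R_{1/t}w$ satisfies $\|Du\|\le\beta/\alpha$ and $\|u\|_2^2\le t\beta^2/\alpha$. Since $w=u/t-\mathcal Au$, Dynkin's formula gives
$$\Big\|\int_0^tw(m_s)\,ds\Big\|_2\le3\|u\|_2+\sqrt{2\alpha t}\,\|Du\|\le5\beta\sqrt{t/\alpha}.\tag{19}$$

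Taking $w=\delta Y$ and using (3) proves (b). Next, for any $u\in\operatorname{Dom}\mathcal A$, take $w=\mathcal Au+\delta Y$ and $\beta=\|Y-(\alpha-J)Du\|$. Letting $\beta\to0$ proves (15). Thus $\mathsf M^u$ is the Dynkin martingale, and density of $\operatorname{Dom}\mathcal A$ gives (c). Parts 1 and 2 are proved.

### 6.5. The equation

Continue with the stationary process. For $G\in\mathcal C$, the Dynkin martingales of $G_N$ are continuous, with bounded bracket rates $2\alpha\|D_NG_N\|_{L^2}^2$. Along a subsequence they converge in law, jointly with $\bar m^N$, to a continuous martingale $\tilde{\mathsf M}$ with bracket $2\alpha\int_0^t\|DG(m_s)\|_{L^2}^2ds$.

To identify it, take $F$ bounded and continuous, $u=\mathcal R_1F$, and $u_N=(1-\mathcal A_N)^{-1}F(\bar m^N)$. Approximate $u$ in $L^2(\mu)$ by bounded continuous functions. Lemma 5 and stationarity then show that the Dynkin martingale of $u_N$ at time $t$ converges jointly to $\mathsf M^u_t$. Strong convergence of the gradients and Fatou's lemma give
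$$E|\tilde{\mathsf M}_t-\mathsf M^u_t|^2\le2\alpha t\|DG-Du\|^2.$$
Such $u$ are dense in $\mathsf H$, so $\tilde{\mathsf M}$ is a version of $\mathsf M^G$.

For $G=\langle\cdot,\psi\rangle$, the bracket rate is $2\alpha\|P_m\psi\|_{L^2}^2=\sigma^2\|B(m)^*\psi\|_{L^2}^2$. The martingale representation theorem [DZ, Theorem 8.2], applied in a negative Sobolev space, gives the stochastic integral in (6).

For the drift, $(\alpha-J)DG=X_\psi+\alpha P_\gamma\psi$. Approximating $\psi$ by piecewise linear functions gives $-I_t(X_\psi)=\int_0^t\mathcal J_s(\psi)\,ds$. The field $P_\gamma\psi$ is the limit in $\mathbf L$ of
$$Y_\varepsilon=\sum_i\varphi_i\,\big(\gamma(x_i)\times\psi(x_i)\big)\times\gamma.$$
Since $\operatorname{div}_y(P_yv)=-2y\cdot v$ on $S^2$, the rotational version of (7) gives
$$-\delta Y_\varepsilon(m_s)=\mathcal J_s(h_{s,\varepsilon})-2\sum_i\psi(x_i)\cdot m_s(x_i).$$
Property (b) gives convergence of the time integrals in $L^2$. This proves (6). ∎

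## References

- [AD] L. Andersson, B. Driver, *Finite dimensional approximations to Wiener measure and path integral formulas on manifolds*, J. Funct. Anal. 165 (1999).
- [BGHZ] Y. Bruned, F. Gabriel, M. Hairer, L. Zambotti, *Geometric stochastic heat equations*, arXiv:1902.02884.
- [BGJ] Z. Brzeźniak, B. Goldys, T. Jegaraj, *Large deviations and transitions between equilibria for stochastic Landau–Lifshitz–Gilbert equation*, Arch. Ration. Mech. Anal. 226 (2017).
- [BGL] Z. Brzeźniak, F. Gu, L. Li, *Exit times and profiles for the one-dimensional stochastic Landau–Lifshitz–Gilbert equation*, arXiv:2610.34823.
- [BGM] Z. Brzeźniak, S. Gokhale, U. Manna, *Stochastic control of the Landau–Lifshitz–Gilbert equation*, arXiv:2309.10260.
- [DZ] G. Da Prato, J. Zabczyk, *Stochastic Equations in Infinite Dimensions*, Cambridge, 1992.
- [Dr] B. Driver, *Curved Wiener space analysis*, arXiv:math/0403073.
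- [DR] B. Driver, M. Röckner, *Construction of diffusions on path and loop spaces of compact Riemannian manifolds*, C. R. Acad. Sci. Paris 315 (1992).
- [Eb] A. Eberle, *Uniqueness and Non-Uniqueness of Semigroups Generated by Singular Diffusion Operators*, Lecture Notes in Math. 1718, 1999.
- [EL1] K. D. Elworthy, X.-M. Li, *Intertwining and the Markov uniqueness problem on path spaces*, arXiv:1911.10969.
- [EL2] K. D. Elworthy, X.-M. Li, *Itô maps and analysis on path spaces*, arXiv:math/0605089.
- [GH] E. Gussetti, A. Hocquet, *A pathwise stochastic Landau–Lifshitz–Gilbert equation with application to large deviations*, J. Funct. Anal. 285 (2023).
- [GJ] P. Gonçalves, M. Jara, *Nonlinear fluctuations of weakly asymmetric interacting particle systems*, Arch. Ration. Mech. Anal. 212 (2014).
- [GMMN] Y. Gao, J. Marzuola, J. Mattingly, K. Newhall, *Non-local SPDE limits of spatially-correlated-noise driven spin systems derived to sample a canonical distribution*, arXiv:2007.13612.
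- [GOVW] N. Grunewald, F. Otto, C. Villani, M. Westdickenberg, *A two-scale approach to logarithmic Sobolev inequalities and the hydrodynamic limit*, Ann. Inst. H. Poincaré Probab. Stat. 45 (2009).
- [GP] M. Gubinelli, N. Perkowski, *The infinitesimal generator of the stochastic Burgers equation*, Probab. Theory Related Fields 178 (2020).
- [Hs] E. P. Hsu, *Stochastic Analysis on Manifolds*, AMS, 2002.
- [KV] C. Kipnis, S. R. S. Varadhan, *Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions*, Comm. Math. Phys. 104 (1986).
- [LZ] T. Lyons, W. Zheng, *A crossing estimate for the canonical process on a Dirichlet space and a tightness result*, Astérisque 157–158 (1988).
- [Ne] M. Neklyudov, *Hashimoto transform for stochastic Landau–Lifshitz–Gilbert equation*, arXiv:1401.2520.
- [RWZZ] M. Röckner, B. Wu, R. Zhu, X. Zhu, *Stochastic heat equations with values in a manifold via Dirichlet forms*, arXiv:1711.09570.
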